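\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincoro}[main]{Corollary}
\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{claim}{Claim}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\Li{\mathscr{L}}
\def\PP{\mathcal{P}}
\def\EE{\mathcal{E}}
\def\OO{\mathbf{O}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}
\title{Ancient Ricci flows coming out of Ricci-flat ALE orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth ancient ALE Ricci flows which are not Ricci-flat. They exist in every even dimension $n\geq4$ and, in dimension $4$, for every group at infinity $\Gamma\subset SU(2)$ of order at least $3$. Their tangent flow at $-\infty$ is a flat cone, and they come out of Ricci-flat K\"ahler ALE orbifolds. These orbifolds are thus dynamically unstable although they are linearly stable. The proof rests on an instability criterion for Ricci-flat orbifolds which are singular in codimension four. As a consequence, the positive mass theorem for ALE $4$-manifolds fails for every group of order at least $3$.
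\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A Ricci flow which resembles a flat cone $\RR^n/\Gamma$ over a long range of scales is modelled, at the bottom of this range, on an ancient solution whose tangent flow at $-\infty$ is that cone. Ricci-flat ALE metrics are the static solutions of this kind. The existence of other ones is closely tied to the dynamical stability of Ricci-flat ALE spaces. In this article we show that other ones do exist.

\subsection*{The stability problem for Ricci-flat ALE spaces}

Deruelle and Ozuch \cite{DO1} adapted Perelman's $\lambda$-functional to the ALE setting, obtaining a functional $\lambda_{\operatorname{ALE}}$ which is nondecreasing along the Ricci flow. Assuming a \L{}ojasiewicz inequality, they proved in \cite{DO2} the following alternative for a Ricci-flat ALE metric. If it is a local maximum of $\lambda_{\operatorname{ALE}}$, then it is dynamically stable. If it is not, then a uniformly ALE ancient flow with positive scalar curvature comes out of it. They point out that no unstable example is known. Indeed, Ricci-flat K\"ahler ALE manifolds are stable, see also \cite{DK,KP,SW}.

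Lopez and Ozuch \cite[Question 1.2]{LO} later asked which ancient flows have tangent flow $\RR^4/\Gamma$ at $-\infty$. For $\Gamma\subset SU(2)$ they proved a Liouville theorem: under a spin hypothesis and a mild decay assumption, ancient ALE flows are static and hyperk\"ahler.

Our main result gives what are, to our knowledge, the first ancient ALE flows which are not Ricci-flat.

\begin{main}[Ancient ALE Ricci flows]\label{thm-A}
Let $n=2m\geq4$. Let $\Gamma$ be either
\begin{itemize}
\item any finite subgroup of $SU(2)$ of order at least $3$, if $n=4$, or
\item the subgroup of $SU(m)$ generated by $\operatorname{diag}(\zeta,\zeta^2,\dots,\zeta^2)$, where $\zeta=e^{2\pi i/(2m-1)}$.
\end{itemize}
Then there are a Ricci-flat K\"ahler ALE orbifold $(X,g_b)$ asymptotic to $\RR^n/\Gamma$ and a complete ancient Ricci flow $(g(t))_{t\leq t_0}$ on a smooth manifold $M^n$ such that:
\begin{enumerate}
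\item $g(t)$ has positive scalar curvature and uniformly bounded Ricci curvature;
\item $g(t)$ is ALE with group $\Gamma$, uniformly in time, its mass vanishes, and $\lambda_{\operatorname{ALE}}(g(t))>0$;
\item as $t\to-\infty$, $(M,g(t))$ converges to $(X,g_b)$ in the pointed Gromov--Hausdorff sense, and away from the singular set the convergence is exponentially fast in every weighted H\"older norm, up to diffeomorphisms;
\item the tangent flow at $-\infty$ is the flat cone $\RR^n/\Gamma$.
\end{enumerate}
\end{main}

The orbifolds $X$ are Ricci-flat and K\"ahler, hence linearly stable \cite{DWW}. The instability is not seen by the Lichnerowicz operator because it changes the topology: the flow resolves the singular set with the orientation \emph{opposite} to the complex one. In particular, the spin hypothesis of \cite{LO} cannot be removed for any $\Gamma\subset SU(2)$ of order at least $3$.

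Among flows coming out of non-flat Ricci-flat ALE spaces, the restrictions on $n$ and $|\Gamma|$ are necessary. If $n$ is odd, then $\Gamma\subset SO(n)$ is trivial, and a Ricci-flat ALE orbifold with trivial group is flat by the Bishop--Gromov inequality. By the same inequality, a non-flat Ricci-flat ALE orbifold asymptotic to $\RR^4/\{\pm1\}$ is smooth. It is then the Eguchi--Hanson space by a recent theorem of Yan \cite{Yan}. This space is a local maximum of $\lambda_{\operatorname{ALE}}$ \cite{DO1}, so no nontrivial ancient flow comes out of it in the sense of \cite{DO2}. We stress that our backward limits are singular. The existence of an unstable \emph{smooth} Ricci-flat ALE metric is not decided here.

Hawking and Pope \cite{HP} conjectured that the positive mass theorem extends to ALE $4$-manifolds. LeBrun \cite{LeB} disproved this for some cyclic groups, and scalar-flat K\"ahler surfaces now provide counterexamples for every group of order at least $3$ except the non-cyclic subgroups of $SU(2)$ \cite{CS,LV,HL}. Theorem \ref{thm-A} covers these remaining groups.

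\begin{maincoro}\label{coro-B}
Every finite subgroup of $SO(4)$ of order at least $3$ acting freely on $\mathbb{S}^3$ is the group at infinity of a complete scalar-flat ALE $4$-manifold with negative mass.
\end{maincoro}

\subsection*{An instability criterion for Ricci-flat orbifolds}

We call a complete connected Ricci-flat orbifold $(X^n,g_b)$ \emph{nodal} if it is compact or ALE, and if its singular set is a nonempty closed manifold $S^{n-4}$ along which $X$ is modelled on $\RR^{n-4}\times(\RR^4/\{\pm1\})$. The normal spaces $N_s$ of $S$ are defined up to sign, so $\Lambda^2N$ and $\operatorname{End}N$ are vector bundles with connection over $S$. An orthogonal complex structure $J$ on $N$ orients $N$, and its K\"ahler form $\omega$ lies in $\Lambda^+N$. Restricting the curvature tensor of $g_b$ to $N$ gives a four-dimensional curvature operator, whose block on $\Lambda^+N$ we denote by $\mathbf{R}^+$.

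\begin{main}[Instability of nodal Ricci-flat orbifolds]\label{thm-C}
Let $(X^n,g_b)$, $n\geq4$, be a nodal Ricci-flat orbifold. Assume that $N$ carries a parallel orthogonal complex structure $J$ such that, for a constant $\mu>0$,
\begin{equation}\label{eq-mu}
2\left(\mathbf{R}^+-\tr\mathbf{R}^+\right)\omega=\mu\,\omega\quad\text{on }S.
\end{equation}
Then there is a complete smooth ancient Ricci flow with positive scalar curvature and bounded Ricci curvature which converges to $(X,g_b)$ as $t\to-\infty$. It resolves $S$ by a family of Eguchi--Hanson spaces of scale $e^{\mu t/2}$.
\end{main}

Theorem \ref{theo-precise} is a more precise statement. If $n=4$ and $S=\{p\}$, then $\mathbf{R}^+$ is the traceless operator $W^+(p)$, and we are free to choose the orientation at $p$. This gives:

\begin{maincoro}\label{coro-D}
Let $X$ be a compact or ALE Ricci-flat $4$-orbifold whose only singular point $p$ has group $\{\pm1\}$. If $\Rm(p)\neq0$, then a smooth ancient Ricci flow with positive scalar curvature comes out of $X$.
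\end{maincoro}

\subsection*{Earlier work and method of proof}

The idea that an obstruction to gluing Einstein metrics drives an ancient flow is due to Brendle and Kapouleas \cite{BK}. They glued Eguchi--Hanson spaces of both orientations to a flat orbifold $\mathbb{T}^4/\{\pm1\}$. The work closest to ours is that of Deruelle and Ozuch \cite{DO3}. They construct four-dimensional ancient and immortal flows near orbifold solitons with isolated singularities, such as spherical and hyperbolic orbifolds, and they show that the self-dual curvature governs the bubbles. For $n=4$, condition \eqref{eq-mu} is the Ricci-flat case of their law, which originates in Biquard's obstruction \cite{Biq}. We follow Biquard's computation of this obstruction. Families of Eguchi--Hanson spaces along a submanifold were used in an elliptic problem by Joyce and Karigiannis \cite{JK}. The new points here are the ALE setting, the singular sets of positive dimension, and the fact that orbifolds with special holonomy satisfy \eqref{eq-mu}.

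Our analysis differs from that of \cite{BK,DO3} and follows the scheme used by Grenier \cite{Gre} for fluid instabilities. We first solve the Ricci flow equation to infinite order in the scale of the bubbles, by matched asymptotic expansions. We then show that the Lichnerowicz operator of the approximate solution is bounded above in $L^2$, uniformly as the bubbles degenerate. A plain energy estimate then produces an exact solution. Neither the stability nor the integrability of $g_b$ is needed.

\subsection*{Outline of paper}

Section \ref{sec-EH} fixes notation and collects the properties of the Eguchi--Hanson metric that we use. In Section \ref{sec-approx} we construct the approximate solution. In Section \ref{sec-exact} we prove the energy estimate and Theorem \ref{thm-C}. In Section \ref{sec-ex} we exhibit the orbifolds of Theorem \ref{thm-A} and conclude. The Appendix contains a partial resolution lemma.

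\section{The Eguchi--Hanson metric and its deformations}\label{sec-EH}

\subsection{First definitions and conventions}

A complete manifold or orbifold is \emph{ALE of order $\tau$} if, outside a compact set, it is identified with the complement of a ball in $\RR^n/\Gamma$ in such a way that $g-g_e=O(|x|^{-\tau})$. Here $\Gamma\subset SO(n)$ is finite and acts freely on the sphere, and $g_e$ is the Euclidean metric. Such estimates are understood to hold with all derivatives, each derivative gaining one power of the radius. If $\tau>\frac{n-2}{2}$ and $\R_g\in L^1$, then the mass $m_{\operatorname{ADM}}(g)$ is defined, it vanishes when $\tau>n-2$, and
\[
\lambda_{\operatorname{ALE}}(g):=\inf_{w-1\in C_c^\infty}\int\left(4|\nabla w|^2+\R_gw^2\right)-m_{\operatorname{ADM}}(g).
\]

Sectional curvatures are $\Rm(v,w,v,w)$, and the curvature operator of the unit sphere is the identity. For a symmetric $2$-tensor $k$ we write
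\[
L_gk:=\Delta k+2\Rm\ast k-\Ric\circ k-k\circ\Ric,\qquad \EE_g(k):=\int|\nabla k|^2-2\langle\Rm\ast k,k\rangle,
\]
where $(\Rm\ast k)_{ij}=\Rm_{ipjq}k^{pq}$. The DeTurck vector field is $W(g,\tilde g)^l:=g^{ij}(\Gamma(g)-\Gamma(\tilde g))_{ij}^l$. The linearization of $g\mapsto2\Ric(g)-\Li_{W(g,\tilde g)}g$ at $\tilde g$ is $-L_{\tilde g}$.

\subsection{The kernel of the Lichnerowicz operator}

Let $Y=T^*\mathbb{CP}^1$ be the minimal resolution of $\CC^2/\{\pm1\}$, with coordinate $y\in\CC^2$ away from the zero section. Let $\theta$ be the standard contact form of $\mathbb{S}^3$ and let $u:=(1+|y|^4)^{1/2}$. The Eguchi--Hanson metric $g_Y$ is hyperk\"ahler, with complex structures $J_i$ and K\"ahler forms
\[
\omega_1=\tfrac12d(u\theta),\qquad\omega_2+i\omega_3=dy_1\wedge dy_2.
\]
It is $U(2)$-invariant, its curvature vanishes nowhere, and $g_Y-g_e$ is a power series in $|y|^{-4}$ without constant term at infinity. The dilations of $\CC^2$ extend to $Y$ and are generated by $Z=\frac12\nabla u$. The form
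\[
\Omega:=\omega_1-\tfrac12\Li_Z\omega_1=\tfrac12d(\theta/u)=O(|y|^{-4})
\]
is closed and anti-self-dual.

For a symmetric tensor $k$ and a $2$-form $\beta$, set $k\cdot\beta:=\beta(k\,\cdot,\cdot)+\beta(\cdot,k\,\cdot)$. We recall the following facts, see \cite[Section 1]{Biq}. The map $k\mapsto(k\cdot\omega_i)_i$ is a parallel homothety from traceless tensors onto $(\Lambda^-)^3$, which turns $-L_Y$ into the Hodge Laplacian. Hence $\EE_Y\geq0$. The space $\OO$ of solutions of $L_Yk=0$ tending to zero at infinity is spanned by the traceless tensors $o_1,o_2,o_3$ defined by $o_i\cdot\omega_j=2\delta_{ij}\Omega$. They are divergence-free and $O(|y|^{-4})$, and
\[
o_1=g_Y-\tfrac12\Li_Zg_Y,\qquad o_2=-\tfrac12\Li_{J_3Z}g_Y,\qquad o_3=\tfrac12\Li_{J_2Z}g_Y.
\]
For small $c=\sum c_io_i\in\OO$, put $V_c:=\frac12(-c_1Z-c_2J_3Z+c_3J_2Z)$ and
\begin{equation}\label{eq-gc}
g_c:=(1+c_1)\exp(V_c)^*g_Y=g_Y+c+O(\|c\|^2).
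\end{equation}
These metrics are homothetic to $g_Y$. Since $V_c=O(|y|)$, they depend smoothly on $c$ in each of the norms $\sup u^{j/2}|\nabla^j\cdot|$.

We denote by $\Pi$ the $L^2$-projection onto $\OO$. We extend it by
\[
\Pi k:=\sum_i\frac{o_i}{2\|\Omega\|_{L^2}^2}\lim_{R\to\infty}\int_{\{|y|\leq R\}}\langle k\cdot\omega_i,\Omega\rangle
\]
whenever the limits exist. We define a symmetric bilinear operator $Q$ by
\[
2\Ric(g)-\Li_{W(g,g_Y)}g=-L_Yk+Q(k,k)+\text{cubic terms},\qquad g=g_Y+k.
\]

\begin{lemma}\label{lemma-proj}
The following identities hold.
\begin{enumerate}
\item If $V=Ay+O(|y|^{-1})$ with $A$ symmetric, then $\Pi(\Li_Vg_Y)=-\frac12(\tr A)\,o_1$.
\item Let $\mathbf{R}$ be an algebraic curvature tensor on $\RR^4$, and let $(\mathbf{R}^+_{ij})$ be its block on $\Lambda^+$ in the standard basis. If $k=-\frac13\mathbf{R}(\cdot,y,\cdot,y)$ outside a compact set, then the linearized Ricci tensor satisfies $\Pi(\Ric'_Y(k))=-\sum_i\mathbf{R}^+_{i1}\,o_i$.
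\item If $c,c'\in\OO$, then $\Pi(Q(c,c'))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an observation on exact forms.

\begin{claim}\label{claim-exact}
Let $\beta$ be an exact $2$-form on $Y$ with $\beta=F+O(|y|^{-2})$, where $F$ is constant. Let $F_1$ be the coefficient of $F$ on the Euclidean K\"ahler form. Then $\int_{\{|y|\leq R\}}\langle\beta,\Omega\rangle\to-F_1\|\Omega\|_{L^2}^2$.
\end{claim}

On the end, $\beta$ has a primitive which differs from $\frac12\iota_ZF$ by a bounded form. Since $H^1(\mathbb{RP}^3;\RR)=0$, it differs from a global primitive by an exact form. By Stokes' formula, the limit in the claim is therefore $-\lim\int_{\{|y|=R\}}\frac12\iota_ZF\wedge\Omega$. This is a $U(2)$-invariant linear function of $F$, hence a multiple of $F_1$. The multiple is found by taking $\beta=\frac12\Li_Z\omega_1=\omega_1-\Omega$. This proves the claim.

For (1), apply the claim to $\beta=\Li_V\omega_i$. Its anti-self-dual part is that of $\frac12(\Li_Vg_Y)\cdot\omega_i$, and $F_1=\frac12(\tr A)\delta_{i1}$.

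For (2), let $g_\tau$ be a path of metrics through $g_Y$ with derivative $k$. Extend $(\omega_i)$ to orthogonal frames $(\omega_i(\tau))$ of $\Lambda^+_{g_\tau}$ of constant length. Let $\beta_i(\tau)$ be the image of $\omega_i(\tau)$ under the curvature operator of $g_\tau$. Up to a constant factor, the $\beta_i(\tau)$ are the curvature forms of $\Lambda^+_{g_\tau}$ in this frame. The connection forms vanish at $\tau=0$, so $\beta_i(0)=0$ and $\beta_i'(0)$ is exact. The anti-self-dual part of $\beta_i(\tau)$ is that of $\frac12\Ric(g_\tau)\cdot\omega_i(\tau)$. Hence the anti-self-dual part of $\beta_i'(0)$ is that of $\frac12\Ric'_Y(k)\cdot\omega_i$. Finally $\beta_i'(0)=\mathbf{R}(\omega_i)+O(|y|^{-4})$, and Claim \ref{claim-exact} applies with $F_1=\mathbf{R}^+_{i1}$.

For (3), write $g_{\tau c}=g_Y+\tau c+\tau^2k+\dots$, where $k=O(1)$. As $c$ is traceless and divergence-free, $W(g_{\tau c},g_Y)=\tau^2V+\dots$, where $V=O(|y|^{-1})$. Since $g_{\tau c}$ is Ricci-flat, $Q(c,c)=L_Yk-\Li_Vg_Y$. Both terms have zero projection, by integration by parts. We conclude by polarization.
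\end{proof}

\subsection{Linear estimates}

We now consider translation-invariant symmetric $2$-tensors on $\RR^{n-4}\times Y$. They have \emph{vertical}, \emph{mixed} and \emph{horizontal} components, which are symmetric tensors, $1$-forms and functions on $Y$. The Lichnerowicz operator, still denoted $L_Y$, acts on the last two kinds as the rough Laplacian. Its decaying kernel is thus still $\OO$, and $\Pi$ only involves the vertical part.

\begin{lemma}\label{lemma-inner}
\begin{enumerate}
\item Let $i\in\{1,2\}$. Let $f$ be purely mixed if $i=1$, and without mixed part if $i=2$. Assume that $f$ has an expansion at infinity in the terms $|y|^{-i-2-2j}\log^l|y|$, $j\geq0$, and that $\Pi f=0$. Then there is a unique decaying $k$ with $L_Yk=f$ and $\Pi k=0$. It is of the same type as $f$, and has an expansion in the terms $|y|^{-i-2j}\log^l|y|$, $j\geq0$.
\item There is $C>0$ such that for every $R\geq1$ and every $h$ supported in $\{u\leq R^2\}$,
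\[
\int_Yu|\nabla h|^2\leq CR^2\,\EE_Y(h)+C\int_Y|h|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the standard theory on ALE manifolds \cite{Bar}, $L_Y$ is Fredholm from the weighted H\"older space of tensors $O(|y|^{-1/2})$ to that of tensors $O(|y|^{-5/2})$. Its kernel and cokernel are both $\OO$. This gives $k$. The expansion follows by separating variables on the end, one order at a time. Besides the terms forced by $f$ and by $g_Y-g_e$, only decaying homogeneous harmonic tensors on $\RR^4$ can appear. Invariance under $\pm1$ forces their degree to be odd for mixed components and even for the others.

(2) On the homogeneous Sobolev space $\dot H^1$, the form $\EE_Y$ is nonnegative, is a compact perturbation of $\|\nabla\cdot\|^2_{L^2}$, and has null space $\OO$. It is therefore coercive on the closed complement of $\OO$ consisting of the tensors orthogonal to $\OO$ in $L^2(\{u\leq2\})$. Write $h=h'+c$ accordingly. Then $\|\nabla h'\|_{L^2}^2\leq C\EE_Y(h')=C\EE_Y(h)$ and $\|c\|\leq C\|h\|_{L^2}$. The result follows because $\int u|\nabla o_i|^2<\infty$.
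\end{proof}

\section{Approximate solutions to all orders}\label{sec-approx}

In this section and the next, $(X,g_b)$, $J$ and $\mu$ are as in Theorem \ref{thm-C}. We set
\[
\ve=\ve(t):=e^{\mu t/2},
\]
and we only consider very negative times.

\subsection{A first approximation}

Let $r>0$ be a smooth function on $X\setminus S$ which equals the distance to $S$ on a tubular neighborhood $\{r\leq3r_1\}$ and is constant outside a larger one. We identify this neighborhood with a subset of $N/\{\pm1\}$ by the normal exponential map, and we denote the fibre variable by $x$. The structure group of this bundle, with its connection, is $U(2)/\{\pm1\}$. Replacing each fibre by its resolution $Y$ defines a smooth manifold $M$ containing $X\setminus S$.

Let $g_S$ be the induced metric on $S$. If $\gamma$ is a $U(2)$-invariant metric on the fibre, then $g_S\oplus\gamma$ denotes the metric defined by means of the connection. Since $S$ is totally geodesic and $g_b$ is invariant under $x\mapsto-x$, the expansion in Fermi coordinates reads
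\begin{equation}\label{eq-fermi}
g_b=g_S\oplus g_e+H,\qquad H=H^N(x)+H^T(x)+O(r^3),
\end{equation}
where $H^N=-\frac13\Rm(\cdot,x,\cdot,x)|_N$ and $H^T=-\Rm(\cdot,x,\cdot,x)|_{TS}$.

Put $y=x/\ve$, and let $g_\ve$ be the metric $\ve^2g_Y$ in the variable $y$. Time derivatives are always taken at fixed $x$, so that $\partial_tg_\ve=\mu\ve^2o_1$. Fix a cut-off function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We define metrics on $M$ by
\[
G_0(t):=\begin{cases}g_S\oplus g_\ve+(1-\chi(r/\ve))H&\text{on }\{r\leq r_1\},\\ g_b+\chi(r/r_1)(g_\ve-g_e)&\text{on }\{r\geq2\ve\}.\end{cases}
\]
They have uniformly bounded geometry at the scale $\rho:=(\ve^4+r^4)^{1/4}$. Near $S$ we have $\rho^2=\ve^2u$. Our aim is to make the following quantity vanish to infinite order:
\[
\Psi(g):=\rho^2\left(\partial_tg+2\Ric(g)-\Li_{W(g,G_0)}g\right).
\]

\subsection{Function spaces}

If $X$ is ALE, we fix a smooth function $\varphi\geq0$ which vanishes on $\{r\leq3r_1\}$ and equals $\sqrt\mu$ times the Euclidean radius far out on the end. If $X$ is compact, we set $\varphi=0$. A tensor $k$ \emph{decays fast} if $e^\varphi\nabla^jk$ is in $L^2$ near infinity for all $j$.

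Near $S$, we take components of tensors in a coframe $(ds,\ve\,dy)$ given by coordinates $s$ on $S$ and a local unitary trivialization of $N$. Near the zero section of $Y$, $dy$ stands for any smooth coframe.

\begin{defn}\label{def-P}
Let $a$ be an integer and $b$ an even integer. A family $k(t)$ of symmetric $2$-tensors on $M$ belongs to $\PP^{a,b}$ if the following hold.
\begin{enumerate}
\item On the sets $\{|y|\leq C\}$, its components have expansions in the terms $\ve^it^l$, $i\geq a$, with coefficients smooth in $(s,y)$.
\item On the sets $\{r\geq C^{-1}\}$, it has an expansion in the terms $\ve^jt^l$, $j\geq b$ even, in the Fr\'echet space of smooth tensors which decay fast.
\item On $\{\ve\leq r\leq r_1\}$, its components are jointly polyhomogeneous in $r$ and $q:=\ve/r$. The terms are $r^iq^j\log^lr\log^{l'}q$ with $i\geq a$ and $j\geq b$ even, and the coefficients are smooth in $(s,x/r)$.
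\item In (1) and (3), $i$ is odd for the mixed components and even for the others.
\end{enumerate}
Each order involves finitely many logarithms, and the expansions may be differentiated term by term.
\end{defn}

This is the usual notion of polyhomogeneity on a manifold with corners \cite{Mel}, with a parity condition. A change of trivialization replaces $dx$ by a rotation of $dx+A(s)x\,ds$, so the definition does not depend on the trivialization. If $k\in\PP^{a,b}$ and $\kappa<\min(a,b)$, then $\rho^j|\nabla^jk|\leq C\ve^\kappa e^{-\varphi}$.

An element $k\in\PP^{a,b}$ has two leading coefficients, both polynomial in $t$.
\begin{itemize}
\item The \emph{inner coefficient} $k_Y$ is the coefficient of $\ve^a$ in (1). It is a family over $S$ of tensors as in Lemma \ref{lemma-inner}, with an expansion in the terms $|y|^{a-j}\log^l|y|$, $j\geq b$ even. It vanishes if and only if $k\in\PP^{a+1,b}$.
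\item The \emph{outer coefficient} $k_X$ is the coefficient of $\ve^b$ in (2). It is a tensor on $X\setminus S$ with an expansion in the terms $r^{i-b}\log^lr$, $i\geq a$. It vanishes if and only if $k\in\PP^{a,b+2}$.
\end{itemize}
Conversely, any such $k_Y$ or $k_X$ with the right parity is the leading coefficient of
\begin{equation}\label{eq-extend}
\chi(r/r_1)\,\ve^ak_Y\in\PP^{a,b},\qquad\text{respectively}\qquad(1-\chi(r/\ve))\,\ve^bk_X\in\PP^{a,b}.
\end{equation}
Here $k_Y$ is viewed as a tensor on $M$ by means of the connection and of the coframe $(ds,\ve\,dy)$.

\begin{lemma}\label{lemma-model}
We have $\Psi(G_0)\in\PP^{0,4}$. If $g\in G_0+\PP^{2,4}$ and $k\in\PP^{a,b}$ with $a\geq2$ and $b\geq4$, then $\Psi(g+k)-\Psi(g)\in\PP^{a,b}$. Its inner and outer coefficients are
\[
-u\,L_Yk_Y\qquad\text{and}\qquad r^2\left(\partial_t+\tfrac{b\mu}{2}-L_{g_b}\right)k_X.
\]
\end{lemma}

\begin{proof}
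Near $S$, the components of $G_0$, of $g$ and of their inverses satisfy (1), (3) and (4) with $a=b=0$. The tensor $\Psi(g)$ is a sum of contractions of these components and of their derivatives, where each space derivative comes with a factor $\rho$ and the time derivative with a factor $\rho^2$.

The operator $\rho\partial_x$ preserves the orders and the parity of $i$. The operator $\rho\partial_s$ raises $i$ by one and adds a horizontal index. The operator $\rho^2\partial_t$ raises $i$ by two. Thus the rule that $i$ is congruent modulo $2$ to the number of horizontal indices is preserved by all operations.

At the lowest inner order, $s$- and $t$-derivatives drop out, and $g$ and $G_0$ reduce to the product $\RR^{n-4}\times Y$. At the lowest outer order they reduce to the static solution $g_b$, from which they differ at order $j\geq4$. Terms nonlinear in $k$ are of higher order in both senses. The lemma follows.
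\end{proof}

\subsection{The obstructions}

Fix $s_0\in S$. We use normal coordinates on $S$ centered at $s_0$, we trivialize $N$ by radial parallel transport, and we put $\sigma=s/\ve$. The connection form vanishes at $s_0$. So on compact sets in $(\sigma,y)$,
\begin{equation}\label{eq-rescaled}
\ve^{-2}G_0=|d\sigma|^2+g_Y+\ve^2G_2+O(\ve^3).
\end{equation}
The tensor $G_2$ does not depend on $t$, and it is the sum of three terms:
\begin{itemize}
\item a horizontal tensor which depends only on $\sigma$, coming from $g_S$;
\item a mixed tensor $\sum\sigma^\beta d\sigma^\alpha\,K_{\alpha\beta}^\flat$ coming from the connection, where the $K_{\alpha\beta}$ are Killing fields of $g_Y$;
\item the tensor $\tilde\chi\,(H^N(y)+H^T(y))$, where $\tilde\chi:=1-\chi(|y|)$.
\end{itemize}

\begin{lemma}[The first obstruction]\label{lemma-first}
We have $\Psi(G_0)\in\PP^{2,4}$. Its inner coefficient is $uf$, where $f$ is independent of $t$ and $\Pi f=0$.
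\end{lemma}

\begin{proof}
The product metric is Ricci-flat, so by \eqref{eq-rescaled} the orders $0$ and $1$ vanish, and $f=\mu o_1+2\Ric'(G_2)|_{\sigma=0}$. Recall that
\[
2\Ric'(k)=-Lk+\Li_{\operatorname{div}k}\,g-\nabla^2\tr k.
\]
The first two terms of $G_2$ do not contribute to the vertical part: they have no vertical component, their trace does not depend on $y$, and the vertical part of their divergence is a Killing field. So the vertical part of $f$ is
\[
\mu o_1+2\Ric'_Y(\tilde\chi H^N)-\nabla^2_Y(\tilde\chi\tr H^T).
\]
Since $g_b$ is Ricci-flat, $\tr H^T(y)=\sum_i\Rm(e_i,y,e_i,y)$, where $(e_i)$ is an orthonormal basis of $N_{s_0}$. The Euclidean Laplacian of this function is $2\sum_{i,j}\Rm(e_i,e_j,e_i,e_j)=8\tr\mathbf{R}^+$. As $\nabla^2v=\frac12\Li_{\nabla v}g_Y$, parts (1) and (2) of Lemma \ref{lemma-proj} give
\[
\Pi f=\mu o_1-2\sum_i\mathbf{R}^+_{i1}o_i+2(\tr\mathbf{R}^+)o_1.
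\]
This vanishes by \eqref{eq-mu}.
\end{proof}

The later obstructions are removed by deforming the bubbles. We still denote by $\OO$ the associated vector bundle over $S$ with fibre $\OO$, and by $\Delta_S$ its connection Laplacian. When $n=4$, $\Delta_S=0$.

\begin{lemma}[The higher obstructions]\label{lemma-higher}
Let $a\geq4$ be even, and let $g\in G_0+\PP^{2,4}$ satisfy $\Psi(g)\in\PP^{a,a+2}$. Assume that
\begin{equation}\label{eq-structure}
(g-G_0)_Y=\gamma+\hat c(t),\qquad\text{$\gamma$ independent of $t$},\quad\hat c(t)\in C^\infty(S,\OO).
\end{equation}
Then there is a section $c(t)$ of $\OO$, polynomial in $t$, such that $k:=\chi(r/r_1)\ve^{a-2}c$ has the following properties: $\Psi(g+k)\in\PP^{a,a+2}$, and its inner coefficient $uf$ satisfies $\Pi f=0$.
\end{lemma}

\begin{proof}
Let $c$ be arbitrary for now. Since $o_i=O(|y|^{-4})$, we have $k\in\PP^{a-2,a+2}$, and so $\Psi(g+k)-\Psi(g)\in\PP^{a-2,a+2}$. We compute its inner expansion at $s_0$ in the coordinates of \eqref{eq-rescaled}. There, the rescaled tensor $k$ is
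\[
\ve^{a-2}\Big(c+\ve\sigma^\alpha\partial_\alpha c+\tfrac12\ve^2\sigma^\alpha\sigma^\beta\partial_\alpha\partial_\beta c+\ve^2T(c)+O(\ve^3|t|^p)\Big)
\]
for some $p$. Here $c$ and its derivatives are evaluated at $s_0$, and $T$ is a time-independent linear map coming from the connection.

The Lichnerowicz operator $\Delta_\sigma+L_Y$ of the product annihilates the first two terms. So the orders $a-2$ and $a-1$ vanish. After division by $u$, the coefficient of $\ve^a$ at $\sigma=0$ is the sum of:
\begin{itemize}
\item $\partial_tc-\Delta_Sc$;
\item terms linear in $c(s_0,t)$ with time-independent coefficients, coming from $T$, from $G_2$, from $\gamma$, and from the time derivatives of $\ve$ and $y$;
\item $2Q(\hat c,c)$, and also $Q(c,c)$ if $a=4$.
\end{itemize}
The terms of the last kind have zero projection by Lemma \ref{lemma-proj}(3). Hence adding $k$ changes $\Pi f$ by $(\partial_t+D)c$, where $D=-\Delta_S+B$ and $B$ is a smooth, time-independent endomorphism of $\OO$.

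It remains to see that $\partial_t+D$ is surjective on sections which are polynomial in $t$. The operator $D$ is elliptic with compact resolvent. So $C^\infty(S,\OO)$ is the sum of a finite-dimensional invariant space on which $D$ is nilpotent and an invariant space on which $D$ is invertible. On the first, every solution of the equation with polynomial right-hand side is polynomial. On the second, the finite sum $\sum_j(-\partial_t)^jD^{-j-1}$ is an inverse.
\end{proof}

\subsection{The outer problem and the formal solution}

\begin{lemma}\label{lemma-outer}
Let $\nu\geq2\mu$. Let $f$ be a tensor on $X\setminus S$ which is polynomial in $t$ and decays fast. Assume that it has an expansion at $S$ in the terms $r^{i-2}\log^lr$, $i\geq0$, with the parity of Definition \ref{def-P}. Then $(\partial_t+\nu-L_{g_b})k=f$ has a solution which is polynomial in $t$, decays fast, and has an expansion in the terms $r^i\log^lr$, $i\geq0$, with the same parity.
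\end{lemma}

\begin{proof}
Near $S$ the operator is $-\Delta_x$ plus terms which lower the order in $r$ by at most one and respect the parity. By separation of variables, each term $r^{i-2}\log^lr\,f_{il}(s,x/r,t)$ is the fibrewise Laplacian of $r^i$ times a polynomial in $\log r$. We solve order by order, sum the series by Borel's lemma and cut it off. This reduces the problem to the case where $f$ vanishes to infinite order on $S$, and so is smooth on the orbifold.

The curvature tends to zero at infinity, so $\nu-L_{g_b}$ is self-adjoint and Fredholm on $L^2(X)$. On its kernel we solve by integrating in $t$. On the orthogonal complement we use $\sum_j(-\partial_t)^j(\nu-L_{g_b})^{-j-1}$. The solution is smooth on the orbifold, and its Taylor expansion along $S$ has the required parity.

To prove the decay, let $v\in L^2$ be such that $v':=(\nu-L_{g_b})v$ decays fast. Testing against $w^2v$, where $w=e^{\min(\varphi,R)}$, gives
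\[
\int\left(\nu-|\nabla\varphi|^2-C|\Rm|\right)w^2|v|^2\leq\int w^2|v||v'|.
\]
The bracket is at least $\mu/2$ outside a compact set. Letting $R\to\infty$ gives $e^\varphi v\in L^2$, and the derivatives follow by elliptic estimates. This applies to the kernel and to each term of the finite sum above.
\end{proof}

\begin{prop}\label{prop-formal}
There is $G\in G_0+\PP^{2,4}$ satisfying \eqref{eq-structure} such that
\[
E:=\partial_tG+2\Ric(G)-\Li_{W_0}G,\qquad\text{where }W_0:=W(G,G_0),
\]
satisfies $\|e^\varphi\nabla^j\partial_t^lE\|_{L^2\cap L^\infty}\leq C_{j,l,\kappa}\,\ve^\kappa$ for all $j$, $l$ and $\kappa$.
\end{prop}

\begin{proof}
Let $b\geq4$ be even, and suppose that $\Psi(g)\in\PP^{b-2,b}$. By Lemma \ref{lemma-first}, this holds for $b=4$ and $g=G_0$. We improve $g$ in four steps. Each of them adds a correction of the form \eqref{eq-extend}, and the last three use Lemma \ref{lemma-model}.
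\begin{enumerate}
\item If $b\geq6$, Lemma \ref{lemma-higher} gives a correction in $\PP^{b-4,b}$ after which the inner coefficient $uf$ of $\Psi(g)$ satisfies $\Pi f=0$. If $b=4$, this already holds.
\item Solve $L_Yk_Y=f$ on each fibre by Lemma \ref{lemma-inner}(1) with $i=2$. The solution operator is linear, continuous and $U(2)$-equivariant, so $k_Y$ is smooth over $S$. This gives a correction in $\PP^{b-2,b}$ after which $\Psi(g)\in\PP^{b-1,b}$.
\item The new inner coefficient has odd order, so it is purely mixed and has zero projection. Lemma \ref{lemma-inner}(1) with $i=1$ gives a correction in $\PP^{b-1,b}$ after which $\Psi(g)\in\PP^{b,b}$.
\item Lemma \ref{lemma-outer} with $\nu=b\mu/2$ removes the outer coefficient. This gives a correction in $\PP^{b,b}$ after which $\Psi(g)\in\PP^{b,b+2}$.
\end{enumerate}
This is the induction hypothesis for $b+2$.

Only two corrections have inner order $2$. One comes from step (2) for $b=4$ and has a time-independent coefficient. The other comes from step (1) for $b=6$ and has its coefficient in $\OO$. So \eqref{eq-structure} holds throughout. Both orders of the corrections tend to infinity, and Borel's lemma provides an asymptotic sum $G$. By Lemma \ref{lemma-model}, $\Psi(G)\in\PP^{b,b}$ for every $b$, which is the stated estimate.
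\end{proof}

\section{Instability of nodal Ricci-flat orbifolds}\label{sec-exact}

From now on, norms and covariant derivatives are those of $G(t)$, and constants do not depend on $t$.

\subsection{A uniform bound on the Lichnerowicz operator}

The curvature of $G$ is of size $\ve^{-2}$. The next estimate shows that this does not produce fast-growing modes.

\begin{prop}\label{prop-lower}
For $t$ sufficiently negative, we have $|\partial_tG|+|\Ric(G)|+|\Li_{W_0}G|\leq C$ and
\[
\EE_G(h)\geq-C\|h\|_{L^2}^2\qquad\text{for all }h\in H^1(M).
\]
\end{prop}

\begin{proof}
Fix $s_0\in S$ and use the coordinates of \eqref{eq-rescaled}. Let $\bar g$ be the product of the flat metric $|ds|^2$ with the Ricci-flat fibre metric $\ve^2g_c$, where $c=\ve^2\hat c(s_0,t)$. We claim that on the fibre over $s_0$, for $r\leq r_1$,
\begin{equation}\label{eq-close}
|\nabla^{\bar g,j}(G-\bar g)|\leq C\rho^{2-j},\qquad j=0,1,2.
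\end{equation}
Indeed, consider the region $|s|\leq\rho$. The variation of $g_S$, the connection terms and $H$ are all $O(\rho^2)$ there. By \eqref{eq-structure}, $G-G_0$ is the sum of $\ve^2\hat c$, of $\ve^2\gamma=O(\ve^2)$, and of an element of $\PP^{3,4}$, which is $O(\ve^2)$ too. By \eqref{eq-gc}, the term $\ve^2\hat c$ is accounted for in $\bar g$ up to $O(\ve^4|t|^{2p}+\rho\,\ve^2|t|^p)$, for some $p$. All these bounds hold with scale-invariant derivatives, which proves \eqref{eq-close}.

It follows that the connections of $G$ and $\bar g$ differ by $O(\rho)$, their curvatures by $O(1)$, and their volume forms by a factor $1+O(\rho^2)$. In particular $\Ric(G)$ is bounded. The tensor $\partial_tG$ is bounded by construction, and then so is $\Li_{W_0}G=\partial_tG+2\Ric(G)-E$.

Let now $h$ be supported in $\{\rho\leq r_0\}$, where $r_0\leq r_1$ is to be chosen. We discard the horizontal derivatives of $h$. The contribution of the fibre over $s_0$ to $\EE_G(h)$ is then at least
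\[
\bar\EE(h)-C\int\rho^2|\bar\nabla h|^2-C\int|h|^2,
\]
where $\bar\EE$, $\bar\nabla$ and the integrals refer to the fibre with the metric $\ve^2g_c$. This fibre is homothetic to $g_Y$ by a map which changes $u$ by a bounded factor. So $\bar\EE\geq0$, and Lemma \ref{lemma-inner}(2), with $R$ comparable to $r_0/\ve$, rescales to
\[
\int\rho^2|\bar\nabla h|^2\leq Cr_0^2\,\bar\EE(h)+C\int|h|^2.
\]
For $r_0$ small and fixed, the contribution of each fibre is therefore at least $-C\int|h|^2$. Integrating over $S$ proves the estimate for such $h$.

For $h$ supported in $\{\rho\geq r_0/2\}$ the estimate is clear, because the curvature is bounded there. In general, choose functions with $\chi_1^2+\chi_2^2=1$ subordinate to these two regions and with bounded gradients, and use
\[
\EE_G(h)=\sum_i\EE_G(\chi_ih)-\sum_i\int|\nabla\chi_i|^2|h|^2.\qedhere
\]
\end{proof}

\subsection{An instability result}

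\begin{theo}\label{theo-precise}
Under the assumptions of Theorem \ref{thm-C}, there are $t_0$ and complete metrics $(g(t))_{t\leq t_0}$ on $M$ solving $\partial_tg=-2\Ric(g)+\Li_Vg$, such that for all $j\geq0$,
\begin{equation}\label{eq-final}
\rho^j|\nabla^j(g-G_0)|+\rho^{j+1}|\nabla^jV|\leq C_j\,\ve^{3/2}e^{-\varphi}.
\end{equation}
Their Ricci curvature is uniformly bounded and their scalar curvature is positive.
\end{theo}

The vector field $V$ is bounded, so pulling back by the flow of $-V$ gives an ancient Ricci flow. By \eqref{eq-final} it converges to $(X,g_b)$ as $t\to-\infty$, in the pointed Gromov--Hausdorff sense and smoothly away from $S$. Near $S$, the metrics $\ve^{-2}g(t)$ converge to $\RR^{n-4}\times Y$. So Theorem \ref{theo-precise} implies Theorem \ref{thm-C}.

\begin{proof}[Proof of Theorem \ref{theo-precise}]
We look for $g=G+h$ with $V=W_0+W(g,G)$. The equation becomes the strictly parabolic system
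\begin{equation}\label{eq-h}
\begin{split}
\partial_th&=L_Gh+\Li_{W_0}h+\mathcal{N}(h)-E,\\
\mathcal{N}(h)&=(g^{ij}-G^{ij})\nabla_i\nabla_jh+g^{-1}\ast g^{-1}\ast\nabla h\ast\nabla h+g^{-1}\ast\Rm(G)\ast h\ast h.
\end{split}
\end{equation}
For $t_1<t_0$, let $h$ be the solution with $h(t_1)=0$. The metrics $G(t)$ have bounded geometry on compact time intervals. So $h$ exists on a maximal interval $[t_1,t_2]\subset[t_1,t_0]$ on which
\begin{equation}\label{eq-boot}
|h|+|\nabla h|+|\nabla^2h|\leq\ve^2.
\end{equation}

\begin{claim}\label{claim-small}
On $[t_1,t_2]$ we have $e^\varphi|\nabla^jh|\leq C_{j,\kappa}\,\ve^\kappa$ for all $j$ and $\kappa$, with constants independent of $t_0$, $t_1$ and $t_2$.
\end{claim}

Put $v=e^\varphi h$. We may regard \eqref{eq-h} as a linear system for $h$, with bounded coefficients on $[t_1,t_2]$, zero initial data and a source which decays fast. Hence $v(t)\in H^2$, and the integrations by parts below are justified.

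By \eqref{eq-boot} and $|\Rm(G)|\leq C\ve^{-2}$, we have $|\mathcal{N}(h)|\leq C|h|+C\ve^2|\nabla h|$. Next,
\[
2\langle\Li_{W_0}h,h\rangle=W_0(|h|^2)+\Li_{W_0}G\ast h\ast h.
\]
Since $W_0$, $\Li_{W_0}G$ and $\nabla\varphi$ are bounded, the integral of this term against $e^{2\varphi}$ is at most $C\|v\|^2_{L^2}$. Using also the bounds on $\partial_tG$ and $\Ric(G)$, we obtain
\[
\frac{d}{dt}\|v\|_{L^2}^2\leq-2\EE_G(v)+\ve^2\|\nabla v\|_{L^2}^2+C\|v\|_{L^2}^2+\|e^\varphi E\|_{L^2}^2.
\]
Now $\|\nabla v\|_{L^2}^2\leq\EE_G(v)+C\ve^{-2}\|v\|_{L^2}^2$. Propositions \ref{prop-lower} and \ref{prop-formal} therefore give
\[
\frac{d}{dt}\|v\|_{L^2}^2\leq C_*\|v\|_{L^2}^2+C_\kappa e^{\kappa\mu t},
\]
where $C_*$ does not depend on $\kappa$. For $\kappa\mu>C_*$, Gr\"onwall's inequality yields $\|v(t)\|_{L^2}\leq C_\kappa\ve(t)^\kappa$.

Consider now parabolic cylinders of radius comparable to $\ve(t)$, rescaled to unit size. On them, by \eqref{eq-boot}, the linear system for $h$ has bounded coefficients, and its scalar principal part has Lipschitz coefficients. Local $L^p$ and Schauder estimates apply, up to the initial time since $h(t_1)=0$. They bound $e^\varphi|\nabla^jh|$ in terms of $\|v\|_{L^2}$ and of norms of $e^\varphi E$, at the cost of a power of $\ve$ depending only on $j$ and $n$. As $\kappa$ is arbitrary, Claim \ref{claim-small} follows.

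Take $\kappa=3$ in the claim. If $t_0$ is sufficiently negative, then \eqref{eq-boot} holds with $\ve^2/2$ in place of $\ve^2$, so $t_2=t_0$. We let $t_1\to-\infty$ and apply the Arzel\`a--Ascoli theorem. This gives a solution on $(-\infty,t_0]$ which satisfies the bounds of Claim \ref{claim-small}. Estimate \eqref{eq-final} follows because $G-G_0\in\PP^{2,4}$, and $\Ric(g)$ is bounded because $\Ric(G)$ is.

The associated Ricci flow has bounded curvature on compact time intervals. The maximum principle gives $\R_{g(t)}\geq-\frac{n}{2(t-t')}$ for all $t'<t$, hence $\R_{g(t)}\geq0$. If the scalar curvature vanished somewhere, the strong maximum principle would make the flow static at all earlier times. This is impossible, since $\sup|\Rm(g(t))|$ is comparable to $e^{-\mu t}$.
\end{proof}

\section{Instability of Ricci-flat K\"ahler ALE orbifolds}\label{sec-ex}

\subsection{Dimension four}

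\begin{prop}\label{prop-4d}
Let $\Gamma\subset SU(2)$ be finite with $|\Gamma|\geq3$. There is a hyperk\"ahler ALE orbifold of order at least $3$, with group at infinity $\Gamma$, whose only singular point $p$ has group $\{\pm1\}$ and satisfies $\Rm(p)\neq0$.
\end{prop}

\begin{proof}
Suppose first that $\Gamma$ is cyclic of order $k$. Consider the Gibbons--Hawking metric \cite{GH} $U|dz|^2+U^{-1}\alpha^2$, $d\alpha=\ast dU$, with potential
\[
U=\frac1{|z|}+\sum_{j=1}^{k-2}\frac1{2|z-z_j|},
\]
where $z_1,\dots,z_{k-2}\in\RR^3\setminus\{0\}$ are distinct. It is ALE of order $4$ with group $\Gamma$. Its only singular point $p$ lies over $z=0$ and has group $\{\pm1\}$.

Near $p$ we have $U=|z|^{-1}+U_0+O(|z|)$, with $U_0>0$ because $k\geq3$. The distance to $p$ is $r=2|z|^{1/2}(1+\frac16U_0|z|+O(|z|^2))$. So the Killing field $K$ dual to $\alpha$ satisfies
\[
|K|^2=U^{-1}=\tfrac14r^2\left(1-\tfrac13U_0r^2+O(r^4)\right).
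\]
The field $K$ is linear in normal coordinates at $p$. If $\Rm(p)$ vanished, there would be no term of order $r^4$.

Suppose now that $\Gamma$ is not cyclic. Then $-1\in\Gamma$, and $\bar\Gamma:=\Gamma/\{\pm1\}$ is a dihedral or polyhedral group. It acts on $(Y,g_Y)$ preserving the $\omega_i$, and freely away from the zero section. On the zero section it has three exceptional orbits. Their stabilizers are cyclic, of orders $(2,2,l)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Thus $Y/\bar\Gamma$ is a hyperk\"ahler ALE orbifold with group at infinity $\Gamma$ and three cyclic singular points. One of them, $p$, has order $2$, and $\Rm(p)\neq0$. We resolve the other two by Lemma \ref{lemma-partial}.
\end{proof}

\subsection{Higher dimensions}

\begin{prop}\label{prop-high}
Let $m\geq2$ and let $\Gamma\subset SU(m)$ be the cyclic group of Theorem \ref{thm-A}. There is a nodal Ricci-flat K\"ahler orbifold, ALE of order $2m$ with group $\Gamma$, for which $S=\mathbb{CP}^{m-2}$ and \eqref{eq-mu} holds with $\mu=4(m-1)$.
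\end{prop}

The orbifold is the canonical bundle of the weighted projective space $\mathbb{CP}(1,2,\dots,2)$. Its metric belongs to a known family, see \cite{ACG,MS,AR}. We give the details because we need its curvature.

\begin{proof}
Set $d=m-2$ and $\ell=2m-1$. Write a point of $\mathbb{S}^{2m-1}\subset\CC\times\CC^{m-1}$ as $v=(v_1,v')$, and put $\eta=|v'|^2$ and $\psi=\arg v_1$. Let $\theta$ be the contact form of $\mathbb{S}^{2d+1}$, pulled back by $v'/|v'|$, so that the round metric of $\mathbb{S}^{2d+1}$ is $\theta^2+g_{FS}$. Let $\partial_\theta$ generate the scalar rotations of $v'$. For $\xi>0$, put
\[
\vartheta=(1-\eta)d\psi+\eta\theta,\qquad\vartheta'=\xi\theta-(\xi+1)d\psi,\qquad P=\eta(1-\eta).
\]
For a positive function $F(\xi)$, consider
\begin{equation}\label{eq-ortho}
g_F=(\xi+\eta)\left(\frac{d\xi^2}{4F}+\frac{d\eta^2}{4P}\right)+\frac{F\vartheta^2+P\vartheta'^2}{\xi+\eta}+\xi\eta\,g_{FS}.
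\end{equation}
For $F_0=\xi(\xi+1)$, this is the Euclidean metric in the coordinates $(\sqrt{\xi+1}\,v_1,\sqrt\xi\,v')$. We take
\[
F=\xi(\xi+1)-2\xi^{-d},\quad\xi>1,\qquad\text{so that}\quad F(1)=0,\quad F'(1)=\ell.
\]
The form $\vartheta$ is the contact form of $\mathbb{S}^{2m-1}$, and $g_F$ is obtained from the Euclidean metric by rescaling $d\xi$ and $\vartheta$. So $g_F$ is a smooth metric on $(1,\infty)\times\mathbb{S}^{2m-1}/\Gamma$. It is ALE of order $2m$, because $F/F_0=1+O(\xi^{-m})$.

\emph{Step 1: the metric is Ricci-flat and K\"ahler.} The Euclidean symplectic form
\[
\tfrac12(d\xi\wedge\vartheta+d\eta\wedge\vartheta')+\xi\eta\,\omega_{FS}
\]
is compatible with $g_F$, and defines an almost complex structure $I$. On $\{0<\eta<1\}$, define functions $a_1,a_2>0$ by
\[
d\log a_1=\frac{\xi\,d\xi}{2F}-\frac{\eta\,d\eta}{2P},\qquad d\log a_2=\frac{(\xi+1)\,d\xi}{2F}+\frac{(1-\eta)\,d\eta}{2P}.
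\]
We have $(\xi+\eta)d\psi=\xi\vartheta-\eta\vartheta'$ and $(\xi+\eta)\theta=(\xi+1)\vartheta+(1-\eta)\vartheta'$. So the forms $d\log a_1+id\psi$ and $d\log a_2+i\theta$ are of type $(1,0)$, and $(a_1e^{i\psi},a_2v'/|v'|)$ are holomorphic coordinates. The volume density of $g_F$ in these coordinates is $\xi^dF\cdot\eta^dP\cdot a_1^{-2}a_2^{-2d-2}$. It is constant, since
\[
(\xi^dF)'=\xi^d\big((d+2)\xi+d+1\big),\qquad(\eta^dP)'=\eta^d\big(d+1-(d+2)\eta\big).
\]

\emph{Step 2: the completion is a nodal orbifold.} The circle generated by $K=\partial_\psi+2\partial_\theta$ contains $\Gamma$, and $K/\ell$ has period $2\pi$ on $\mathbb{S}^{2m-1}/\Gamma$. Let $X$ be obtained from $[1,\infty)\times\mathbb{S}^{2m-1}/\Gamma$ by collapsing the orbits of $K$ at $\xi=1$. Write
\[
g_F=\frac{\xi+\eta}{4F}d\xi^2+\frac{F}{\xi+\eta}\vartheta^2+\gamma_\xi.
\]
By comparison with $F_0$, the $\gamma_\xi$ form a smooth family of nonnegative tensors on the sphere. The kernel of $\gamma_\xi$ is spanned by $\xi\partial_\psi+(\xi+1)\partial_\theta$, which equals $K$ at $\xi=1$.

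Take a local slice for the circle action, let $\phi$ be the angle along $K/\ell$, and put $\varsigma^2=\xi-1$. Since $\vartheta(K)=1+\eta$,
\[
g_F=\tfrac{1+\eta}{\ell}\left(d\varsigma^2+\varsigma^2d\phi^2\right)+\gamma_1+\dots
\]
The omitted terms vanish at $\varsigma=0$ and are smooth expressions in $\varsigma^2$, $\varsigma\,d\varsigma$, $\varsigma^2d\phi$ and the slice variables. So $g_F$ is a smooth metric on the product of a disc with the slice. The circle acts freely, except on $\{v_1=0\}$. There the stabilizer has order $2$, and it acts by $-1$ on $v_1$ and on the disc. Thus $X$ is nodal, with $S=\{\xi=\eta=1\}=\mathbb{CP}^d$.

\emph{Step 3: the normal curvature.} We have $N=N_1\oplus N_2$, where $N_1$ is the direction of $v_1$ and $N_2$ that of the disc. These are the image and the kernel of $\nabla\partial_\psi$ on $N$. They are parallel along $S$, because the Killing field $\partial_\psi$ vanishes on $S$. Let
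\[
J:=I\ \text{ on }N_1,\qquad J:=-I\ \text{ on }N_2.
\]
The rotations of $N_1$ fix $\omega$ and rotate its orthogonal complement in $\Lambda^+N$. So $\omega$ is an eigenvector of $\mathbf{R}^+$.

Take orthonormal bases $(e_1,e_2=Ie_1)$ of $N_1$ and $(e_3,e_4=Ie_3)$ of $N_2$, with sectional curvatures $K_{ij}$. The K\"ahler identities give $\mathsf{B}:=\Rm(e_1,e_2,e_3,e_4)=K_{13}+K_{14}=K_{23}+K_{24}$. The eigenvalue of $\omega=e^1\wedge e^2-e^3\wedge e^4$ is $\frac12(K_{12}+K_{34})-\mathsf{B}$, while
\[
\tr\mathbf{R}^+=\tfrac12\sum_{i<j}K_{ij}=\tfrac12(K_{12}+K_{34})+\mathsf{B}.
\]
Hence \eqref{eq-mu} holds with $\mu=-4\mathsf{B}$.

To compute $\mathsf{B}$, let $\Sigma$ be the part of $\{\xi=1\}$ lying over a point of $\mathbb{CP}^d$. It is a component of the fixed set of $K$ and $U(d)$, so it is a totally geodesic surface, tangent to $N_1$. By \eqref{eq-ortho}, its Gauss curvature is $-2\big(P/(1+\eta)\big)''=8(1+\eta)^{-3}$. Thus $K_{12}=1$.

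Along $\Sigma$ we have $\eta=1-\frac12r^2+O(r^4)$. Each unit vector $e$ tangent to $S$ extends to a Killing field, given by an infinitesimal transvection of $\mathbb{CP}^d$, whose squared length along $\Sigma$ is $\eta$. Its covariant derivative vanishes on $N$, because it depends equivariantly on $e$ and $U(d)$ acts trivially on $N$. The Jacobi equation then gives $\Rm(e,e_1,e,e_1)=\frac12$. Therefore $0=\Ric(e_1,e_1)=1+\mathsf{B}+d$, and $\mu=4(m-1)$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Apply Theorem \ref{theo-precise} to the orbifolds of Propositions \ref{prop-4d} and \ref{prop-high}. In the first case, we orient $T_pX$ so that $W^+(p)\neq0$, and we take for $\omega$ an eigenvector with positive eigenvalue. Assertions (1) and (3) follow at once.

By \eqref{eq-final}, $g(t)-g_b$ decays exponentially on the end, uniformly in $t$. Since $g_b$ is ALE of order greater than $n-2$, the same is true of $g(t)$, and its mass vanishes. The infimum defining $\lambda_{\operatorname{ALE}}(g(t))$ is attained \cite{DO1}, so it is positive because $\R_{g(t)}>0$. This proves (2).

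We turn to (4). The rescaled flows $\Lambda^{-1}g(\Lambda t)$ converge to the static cone $\RR^n/\Gamma$ as $\Lambda\to\infty$, in the pointed Gromov--Hausdorff sense and smoothly away from the vertex. It remains to identify the limit of the conjugate heat measures $\nu_t$ based at a point of $M\times\{t_0\}$.

The scalar curvature is nonnegative and $g(t_0)$ has Euclidean volume growth. So Bamler's volume and heat kernel estimates \cite[Theorems 8.1 and 7.1]{Bam1} bound the density of $\nu_t$ by $C(t_0-t)^{-n/2}$; see \cite[Appendix]{Bam2} for the noncompact case. Next, take a smooth function which is constant on a large compact set and equals the squared Euclidean radius far out. Its Laplacian and its derivative along $V$ are uniformly bounded, so its $\nu_t$-mean grows at most linearly in $|t|$.

Any limit of the rescaled measures is therefore a family of probability measures on the cone, with density at most $C|t|^{-n/2}$, which tends to the Dirac mass at the vertex as $t\to0$. The density solves the backward heat equation away from the vertex, hence everywhere since it is bounded. So it is the Gaussian centered at the vertex, which proves (4).
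\end{proof}

\begin{proof}[Proof of Corollary \ref{coro-B}]
Up to conjugation in $O(4)$, the group $\Gamma$ lies in $U(2)$. If $\Gamma\not\subset SU(2)$, the minimal resolution of $\CC^2/\Gamma$ carries a scalar-flat K\"ahler ALE metric \cite{CS,LV}, and its mass is negative \cite{HL}.

If $\Gamma\subset SU(2)$, let $g$ be a time slice of the flow of Theorem \ref{thm-A}. Since $\R_g$ is positive and decays exponentially, there is a positive solution of $6\Delta w=\R_gw$ with $w=1-A|x|^{-2}+O(|x|^{-3})$. Integrating the equation shows that $A>0$. The metric $w^2g$ is scalar-flat. Since $g$ has zero mass, the mass of $w^2g$ is a positive multiple of $-A$.
\end{proof}

\appendix
\section{A partial resolution}

The following is a variant of the Kummer construction \cite{Joy,BM} in which one singular point is kept.

\begin{lemma}\label{lemma-partial}
Let $(X_0,g_0)$ be a hyperk\"ahler ALE $4$-orbifold of order $4$ with singular points $p,q_1,q_2$, the last two being cyclic. For small $\delta>0$ there are hyperk\"ahler ALE orbifolds of order $3$, with the same group at infinity and with $p$ as their only singular point, whose metrics converge smoothly to $g_0$ near $p$ as $\delta\to0$.
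\end{lemma}

\begin{proof}
Fix one of the complex structures, with holomorphic volume form $\Theta$. At $q_i$, choose equivariant holomorphic normal coordinates $z$. The K\"ahler potential is $|z|^2+O(|z|^4)$, and $\Theta$ is a constant multiple of $(1+O(|z|^2))\,dz_1\wedge dz_2$. The minimal resolution of the tangent cone carries a Ricci-flat K\"ahler metric of scale $\delta$ with potential $|z|^2+O(\delta^4|z|^{-2})$ \cite[Chapter 8]{Joy}.

We interpolate between the two potentials on $\delta^{2/3}\leq|z|\leq2\delta^{2/3}$. This gives a K\"ahler form $\omega_\delta$ on the partial resolution. With $\Theta$ suitably normalized,
\[
\Theta\wedge\bar\Theta=(1+f)\,\omega_\delta^2,
\]
where $f$ is supported in $\{|z|\leq2\delta^{2/3}\}$ and is $O(\delta^{4/3})$ with scale-invariant derivatives.

Let $\varrho$ be $\delta$ plus the distance to the exceptional curves. Let $C^{k,\alpha}_\beta$ denote the weighted H\"older spaces of functions $O(\varrho^{-\beta})$, with norms taken on the local cover near $p$. Then $\|f\|_{C^{0,\alpha}_3}\leq C\delta^{10/3}$.

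The metrics $\omega_\delta$ are uniformly equivalent to the two rescaled ALE metrics on fixed neighborhoods of the $q_i$, and to $g_0$ outside smaller ones. So they satisfy a uniform Sobolev inequality and uniform Euclidean volume bounds, and their Green's functions are at most $C\operatorname{dist}^{-2}$. Integrating this bound against $\varrho^{-3}$ and using Schauder estimates, we see that $\Delta:C^{2,\alpha}_1\to C^{0,\alpha}_3$ has a uniformly bounded inverse.

The quadratic term of the equation $(\omega_\delta+i\partial\bar\partial v)^2=(1+f)\omega_\delta^2$ has norm at most $C\delta^{-3}$ as a bilinear map between these spaces. Since $\delta^{10/3}\delta^{-3}\to0$, the contraction principle gives a solution with $\|v\|_{C^{2,\alpha}_1}\leq C\delta^{10/3}$. The resulting K\"ahler metric makes $\Theta$ parallel, so it is hyperk\"ahler. By elliptic regularity it is ALE of order $3$, and it converges smoothly to $g_0$ near $p$.
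\end{proof}

\end{document}
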